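# Huber and Pseudo-Huber Regression under the Leverage Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines when robust regression estimators are asymptotically normal for an arbitrary fixed design with $n$ observations and a growing number $p$ of parameters. For least squares, it suffices that the largest leverage $h$ tends to zero. Huber conjectured in 1981 that the same might be true of robust M-estimators when the loss and the errors are symmetric. Existing theorems for general designs stop near $p=n^{2/3}$. We show that the conjecture holds up to one logarithm, and that the logarithm is necessary. If $h\to0$ and $h\log p$ stays below a small constant, every contrast of the Huber or pseudo-Huber estimator is asymptotically normal with the classical variance. For smooth losses, the Berry–Esseen error has the optimal order $\sqrt h$, and no moment of the errors is needed. If $h\log p$ is a large constant, normality can fail even for Gaussian errors. For smooth losses and asymmetric errors, we obtain the sharp conditions $h\sqrt p\to0$ with recentering and $hp\to0$ without it. These are the two other conditions that Huber proposed.

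## 1 Introduction

Linear models with many parameters arise whenever effects are attached to individual units. A crop trial has one effect for each variety and site, and a wage study has one for each worker and firm. Such designs are sparse and unbalanced, and they bear little resemblance to a matrix with independent entries. The responses often contain outliers, so least squares is replaced by an M-estimator with a bounded score. The reported standard errors still come from a theory in which $p$ is fixed.

Huber (1973) asked how far that theory extends. Let $h$ be the largest diagonal entry of the hat matrix, so that $h\ge p/n$, with equality for balanced designs. He showed that $h\to0$ makes all least squares contrasts asymptotically normal. For robust estimators he needed $hp^2\to0$. In his book (Huber, 1981, Section 7.4), he made three conjectures:

- $hp\to0$ is sufficient in general.
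- $h\sqrt p\to0$ is necessary if the loss or the errors may be asymmetric.
- If both are symmetric, $h\to0$ may already be enough.

The sufficient conditions were weakened in several steps. Yohai and Maronna (1979) required $hp^{3/2}\to0$. Portnoy (1985) required $(p\log n)^{3/2}/n\to0$, together with conditions on the design that suitable random matrices satisfy. Mammen (1989) treated arbitrary designs under $hn^{1/3}(\log n)^{2/3}\to0$, allowing for a bias term. His result is the closest to ours and, to our knowledge, the strongest for general designs. Less smooth scores were studied by Welsh (1989) and He and Shao (2000) under stronger growth conditions. Chiang et al. (2026) recently derived the bias of the check-loss estimator in two-way layouts. None of these results reaches $n^{2/3}\ll p\ll n$.

A second line of work lets $p/n$ tend to a constant (El Karoui et al., 2013; Donoho and Montanari, 2016; Bellec et al., 2022). Its arguments rely on Gaussian or similarly random designs. Lei et al. (2018) handled fixed designs through a second-order Poincaré inequality. They assume a strongly convex loss, which excludes bounded scores, and they impose further conditions on the design. The symmetric conjecture has thus remained open.

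Related ideas appear in the work of Shen and Xia (2023) on robust tensor decomposition. They observed that a robust loss has two phases. Far from the truth it grows only linearly, while inside an *entrywise* neighborhood of the truth the noise supplies curvature. They keep their iterates in that neighborhood by truncation or by leave-one-out sequences. They also report that leave-one-out arguments lose sharpness on the derivatives of the pseudo-Huber loss. Our argument also works in an entrywise neighborhood, using truncation only as a proof device, and Lemma 1 is an analogue of their two-phase property. The new step is to collect all $n$ leave-one-out perturbations in one matrix and to show that its operator norm satisfies a self-improving inequality.

The paper makes three contributions.

1. For symmetric errors, we prove normality of every contrast when $h\to0$ and $h\log p\le c$ (Theorems 1 and 2). For balanced designs, this lowers the required sample size from about $p^{3/2}$ to order $p\log p$. The usual Wald intervals are valid throughout this range.

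2. We show that the logarithm cannot be removed (Theorem 3). The symmetric conjecture is therefore false as stated, and the correct threshold is $h\asymp1/\log p$.

3. For asymmetric errors, we prove that $h\sqrt p\to0$ suffices after recentering, that $hp\to0$ suffices without recentering, and that both conditions are sharp (Theorems 4 and 5). This part refines Mammen's theorem.

## 2 Robust Regression and Leverage

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The standard normal distribution function is $\Phi$. We observe
$$y_i=x_i^\top\beta^*+\xi_i,\qquad i=1,\dots,n,$$
where the errors are i.i.d. The matrix $X\in\mathbb R^{n\times p}$ with rows $x_i^\top$ is deterministic and has rank $p$. Its leverages are $h_i=x_i^\top(X^\top X)^{-1}x_i$. They sum to $p$, and $h=\max_ih_i$.

Given a convex loss $\rho$ with score $\psi=\rho'$, let $\hat\beta$ be any measurable minimizer of
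$$f(\beta)=\sum_{i=1}^n\rho(y_i-x_i^\top\beta).$$
The two leading examples have a fixed parameter $k>0$:

1. *Pseudo-Huber loss:* $\psi(t)=kt/(t^2+k^2)^{1/2}$.
2. *Huber loss:* $\psi(t)=\max\{-k,\min\{t,k\}\}$.

Put $A=\mathbb E\psi'(\xi)$, $\sigma^2=\mathbb E\psi(\xi)^2$ and $v=\sigma/A$. For $a\neq0$, let $\|a\|_X^2=a^\top(X^\top X)^{-1}a$. The standardized contrast and its classical linear approximation are
$$T_a=\frac{a^\top(\hat\beta-\beta^*)}{v\,\|a\|_X},\qquad W_a=\frac{1}{\sigma\|a\|_X}\sum_{i=1}^na^\top(X^\top X)^{-1}x_i\,\psi(\xi_i).$$

The problem is invariant under linear reparametrization, so we may assume $X^\top X=I_p$ whenever convenient. Constants $c,C$ depend only on the loss and the error law. They never depend on $n$, $p$, $X$ or $a$.

## 3 Pseudo-Huber Regression

This section covers every smooth bounded score, with the pseudo-Huber score as the model case.

### 3.1 A truncated objective

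Fix a small $\delta>0$. Let $\Omega$ be the even convex function with $\Omega(0)=\Omega'(0)=0$ and
$$\Omega''(t)=\min\{1,(|t|/\delta-1)_+\}.$$
We compare $f$ with
$$\tilde f(\beta)=f(\beta)+\sum_{i=1}^n\Omega\big(x_i^\top(\beta-\beta^*)\big).\tag{1}$$

The two functions agree on the *tube* $\{\beta:\max_i|x_i^\top(\beta-\beta^*)|\le\delta\}$. Inside the tube, the errors provide curvature. Outside it, the penalty does. Hence $\tilde f$ is strongly convex everywhere with high probability.

The penalty involves $\beta^*$ and is never computed. We show that the minimizer of $\tilde f$ has sub-Gaussian contrasts. By symmetry these are centered at the truth, so the minimizer lies in the tube and equals $\hat\beta$. Proving that a regularizer is inactive is a familiar strategy in nonconvex estimation; see Ma et al. (2020).

### 3.2 Regularity and normal approximation

**Assumption 1 (Noise condition I).** The score $\psi$ is odd and differentiable, with $|\psi|\le B$ and $0\le\psi'\le1$. Its derivative $\psi'$ is $L$-Lipschitz for some $L>0$. The errors are symmetric about zero, and $A,\sigma>0$.

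The bound $\psi'\le1$ is only a normalization. For the pseudo-Huber loss, Assumption 1 holds for every symmetric error law that is not concentrated at zero. Neither a density nor a moment is required.

**Lemma 1 (Two-phase regularity).** *Suppose Assumption 1 holds and $X^\top X=I_p$. There are constants $c,C,\kappa,\delta>0$ and an event $\mathcal E$ with $\mathbb P(\mathcal E^c)\le Cpe^{-c/h}$ such that the following hold.*

1. *On $\mathcal E$, the minimizer $\hat\beta$ is unique, and every $\beta$ satisfies*
$$\langle\nabla f(\beta),\beta-\hat\beta\rangle\ge\kappa\|\beta-\hat\beta\|\min\Big\{\|\beta-\hat\beta\|,\frac{\delta}{2\sqrt h}\Big\}.$$
2. *For every $t>0$,*
$$\mathbb P\Big(\mathcal E\cap\big\{\max_i|x_i^\top(\hat\beta-\beta^*)|>t\big\}\Big)\le Cp\,t^{-2}e^{-ct^2/h}.$$

The first part gives linear growth far from $\hat\beta$ and quadratic growth near it. The second part bounds all fitted values by $O_p(\sqrt{h\log(p/h)})$. The Cauchy–Schwarz inequality would give only $O_p(\sqrt{hp})$.

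**Theorem 1.** *Under Assumption 1, for every design and every $a\ne0$,*
$$\mathbb E\big[(T_a-W_a)^2\,\mathbf 1_{\mathcal E}\big]\le Ch,\qquad \sup_z\big|\mathbb P(T_a\le z)-\Phi(z)\big|\le C\sqrt h+Cpe^{-c/h}.$$

If $h\log p\le c/2$, the second bound is $O(\sqrt h)$. This order cannot be improved. In the location model with $n$ even and errors $\pm1$, the pseudo-Huber estimator equals $\beta^*$ with probability of order $n^{-1/2}=\sqrt h$.

Symmetry may also come from the design. Suppose that $X$ is random, independent of the errors, and invariant in law under sign changes of individual rows. Multiplying each pair $(x_i,y_i)$ by an independent random sign leaves $f$ unchanged and symmetrizes the errors. Theorem 1 then applies conditionally on the new design, even if the original errors are asymmetric.

## 4 Huber Regression

Huber's score has two kinks, so Assumption 1 fails. A density near the kinks takes the place of smoothness.

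### 4.1 Regularity and normal approximation

**Assumption 2 (Noise condition II).** The score is Huber's, and the errors are symmetric about zero. For some $\delta\in(0,k/4]$, the restriction of their law to $[-k-\delta,k+\delta]$ has a density with values in $[b_0^{-1},b_1^{-1}]$.

Nothing is assumed outside this interval. Gaussian, Student and Cauchy errors all qualify.

**Theorem 2.** *Under Assumption 2, the conclusions of Lemma 1 hold, on a possibly enlarged probability space. Moreover, for every design and every $a\neq0$,*
$$\mathbb E\big[(T_a-W_a)^2\,\mathbf 1_{\mathcal E}\big]\le C\sqrt h,\qquad \sup_z\big|\mathbb P(T_a\le z)-\Phi(z)\big|\le Ch^{1/4}+Cpe^{-c/h}.$$

The range of dimensions is the same as in Theorem 1. We do not claim that the exponent $1/4$ is optimal.

### 4.2 Lower bound

The term $pe^{-c/h}$ reflects a real obstruction.

**Theorem 3.** *Let $p\to\infty$, and let $m=m_p$ be positive even integers.*

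1. *Let the errors be $N(0,1)$. Let $\psi$ be Huber's score, or any score in Assumption 1 that is positive on $(0,\infty)$ and constant on $[k,\infty)$. There is $c_1>0$ with the following property. If $m\le c_1\log p$, there are designs with $n=mp+1$ and $h\le1/m$, contrasts $a$, and numbers $s_p\to\infty$ such that $T_a/s_p$ converges in law to the uniform distribution on $\{-1,1\}$. This holds for every choice of minimizer.*
2. *Let $\psi$ be the pseudo-Huber score, and let $m=o(\log p)$. There is a symmetric error law for which, in the one-way layout with $p$ cells of size $m$, some contrast $T_a$ is not tight.*

Taking $m\to\infty$ gives counterexamples with $h\to0$. In the first of them, no centering or scaling produces a nondegenerate normal limit. Combined with Theorems 1 and 2, this locates the threshold at $h\asymp1/\log p$.

The second counterexample uses very heavy tails. We do not know whether the logarithm is needed for a strictly convex loss with light-tailed errors.

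## 5 Variance Estimation and Computation

**Variance estimation.** Let $\hat r_i=y_i-x_i^\top\hat\beta$, and define
$$\hat v=\frac{\big(n^{-1}\sum_i\psi(\hat r_i)^2\big)^{1/2}}{n^{-1}\sum_i\psi'(\hat r_i)}.$$

**Corollary 1.** *Suppose Assumption 1 or 2 holds, $h\to0$ and $h\log p\le c/2$. Then, for every sequence of contrasts,*
$$\frac{a^\top(\hat\beta-\beta^*)}{\hat v\,\|a\|_X}\Rightarrow N(0,1).$$

Throughout the paper, $k$ is fixed in advance. We do not treat an estimated scale.

**Computation.** Take $X^\top X=I_p$ and run gradient descent $\beta_{l+1}=\beta_l-\nabla f(\beta_l)$ from any starting point. Write $e_l=\beta_l-\hat\beta$. Since $f$ is convex with a 1-Lipschitz gradient, $\|\nabla f(\beta_l)\|^2\le\langle\nabla f(\beta_l),e_l\rangle$. On $\mathcal E$, Lemma 1 therefore gives
$$\|e_{l+1}\|\le\|e_l\|-\frac\kappa2\min\Big\{\|e_l\|,\frac{\delta}{2\sqrt h}\Big\}.$$
The error falls by a fixed amount per step in the first phase, and geometrically in the second.

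## 6 Asymmetric Errors, Bias and Optimality

Without symmetry, the estimator has a bias of order $\sqrt{hp}$ standard errors, as Huber (1973) and Mammen (1989) observed. The leave-one-out argument still controls its fluctuations.

**Assumption 3 (Noise condition III).** Assumption 1 holds, except that the symmetry of $\psi$ and of $\xi$ is replaced by $\mathbb E\psi(\xi)=0$.

**Theorem 4.** *Suppose Assumption 3 holds and $h\sqrt p\to0$. There are deterministic vectors $b$ with $\|Xb\|\le C\sqrt{hp}$ such that, for every sequence of contrasts,*
$$T_a-\frac{a^\top b}{v\|a\|_X}\Rightarrow N(0,1).$$
*In particular, $T_a\Rightarrow N(0,1)$ if $hp\to0$.*

Because $h^2p\le h^3n$, Mammen's condition implies ours. Neither condition in Theorem 4 can be relaxed.

**Theorem 5.** *There are an infinitely differentiable score and an error law satisfying Assumption 3 with the following properties. Let $m,p\to\infty$ with $\log p=o(m)$.*

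1. *If $p/m$ is bounded away from zero, there are designs with $h\sim1/m$ and contrasts for which $T_a$ does not converge in law to $N(0,1)$.*
2. *If $\sqrt p/m\to\infty$, there are designs with $h\sim1/m$, contrasts, and constants $\mu_p$ for which $T_a-\mu_p\Rightarrow N(0,2)$.*

In the second case, no recentering restores the classical limit. Small biases in many cells accumulate in a few fitted values, and the corresponding observations cease to carry information.

# Appendix

The standard tools (T1)–(T5) are stated in Appendix D.

## A Proofs under Symmetric Errors

Take $X^\top X=I_p$, $\beta^*=0$ and $\|a\|=1$. Put $w=Xa$, so that $\sum_iw_i^2=1$ and $w_i^2\le h_i=\|x_i\|^2$. We may assume $h\le h_0$ for a small constant $h_0$. Otherwise the claims hold with $\mathcal E=\emptyset$ and a large $C$.

For $u\in\mathbb R^n$, define
$$\tilde f(\beta;u)=\sum_i\big\{\rho(u_i-x_i^\top\beta)+\Omega(x_i^\top\beta)\big\},\qquad \phi(s,t)=\psi(s-t)-\Omega'(t).$$
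Then $-\nabla\tilde f(\beta;u)=\sum_ix_i\phi(u_i,x_i^\top\beta)$. The function $\tilde f(\cdot;u)$ is convex and coercive. Let $\tilde\beta(u)$ be its minimizer of least norm, and set
$$t_j=x_j^\top\tilde\beta(u),\qquad H_0(u)=\sum_i\psi'(u_i)x_ix_i^\top,\qquad R(u)=a^\top\tilde\beta(u)-\frac1A\sum_iw_i\psi(u_i).$$

Under Assumption 1 or 3, we evaluate these quantities at $u=\xi$ and take $\delta=A/(8L)$. Under Assumption 2, we evaluate them at $u=\bar\xi$, the vector of errors clipped to $[-k-\delta,k+\delta]$, and we set $\psi'(s)=\mathbf 1\{|s|\le k\}$. In that case $\psi(\bar\xi_i-t)=\psi(\xi_i-t)$ for $|t|\le\delta$. So in all cases $\nabla\tilde f=\nabla f$ on the tube.

Independence gives a bound that we use repeatedly:
$$\mathbb E\|(H_0-AI)a\|^2=\sum_i\operatorname{Var}(\psi'(\xi_i))\,w_i^2h_i\le h.\tag{2}$$

**Proposition 1.** *Suppose Assumption 1 holds and set $\gamma=h^{1/2}$, or suppose Assumption 2 holds and set $\gamma=h^{1/4}$. There are labels $\ell=(\ell_i)$ such that the pairs $(\ell_i,\xi_i)$ are i.i.d. and $\xi_i$ is symmetric given $\ell_i$. There are also constants $\kappa,\Lambda>0$ and an event $\mathcal G$, determined by $\ell$, with $\mathbb P(\mathcal G^c)\le pe^{-c/h}$. They satisfy the following for every unit vector $a$.*

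1. *On $\mathcal G$, the function $\tilde f$ is $\kappa$-strongly convex, and $\tilde\beta$ is an odd function of the errors.*
2. *On $\mathcal G$, we have $\mathbb P(|a^\top\tilde\beta|>t\mid\ell)\le2e^{-t^2/(2\Lambda^2)}$ for all $t>0$.*
3. *We have $\mathbb E[\mathbf 1_{\mathcal G}\sum_i\operatorname{Var}_i(R)]\le C\gamma^2$. Here $\operatorname{Var}_i$ is the variance over $\xi_i$, given $\ell$ and the other errors.*

Part 2, applied to $a=x_j/\|x_j\|$, implies
$$\mathbb E[t_j^2\mid\ell]\le4\Lambda^2h_j\quad\text{on }\mathcal G.\tag{3}$$
We first derive the main results from the proposition and then prove it.

### A.1 Proof of Lemma 1 and Theorems 1 and 2

**The truncation is inactive.** Apply part 2 to each nonzero row. Use $e^{-x}\le(2/x)e^{-x/2}$ and $\sum_jh_j=p$. On $\mathcal G$, this gives
$$\mathbb P\big(\max_j|t_j|>t\mid\ell\big)\le2\sum_{j:h_j>0}e^{-t^2/(2\Lambda^2h_j)}\le\frac{8\Lambda^2p}{t^2}\,e^{-t^2/(4\Lambda^2h)}.\tag{4}$$
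Let $\mathcal E=\mathcal G\cap\{\max_j|t_j|\le\delta/2\}$. Then $\mathbb P(\mathcal E^c)\le Cpe^{-c/h}$.

On $\mathcal E$, the ball of radius $r_0=\delta/(2\sqrt h)$ around $\tilde\beta$ lies in the tube. Hence $\nabla f(\tilde\beta)=0$, and $f$ is $\kappa$-strongly convex on that ball. By convexity, $\hat\beta=\tilde\beta$ is the unique minimizer.

For $\|e\|\le r_0$, strong convexity gives $\langle\nabla f(\hat\beta+e),e\rangle\ge\kappa\|e\|^2$. For $\|e\|>r_0$, monotonicity along the ray gives
$$\langle\nabla f(\hat\beta+e),e\rangle\ge\langle\nabla f(\hat\beta+r_0e/\|e\|),e\rangle\ge\kappa r_0\|e\|.$$
Together with (4), this proves Lemma 1 under either assumption.

**Linear approximation.** Put $\Gamma^2=\sum_i\mathbb E[\operatorname{Var}_i(R)\mid\ell]$. On $\mathcal G$, oddness gives $\mathbb E[R\mid\ell]=0$. The Efron–Stein inequality (T3) then gives $\mathbb E[R^2\mid\ell]\le\Gamma^2$. Since $T_a-W_a=R/v$ on $\mathcal E$, part 3 yields the first bound of each theorem.

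**Normal approximation.** Let $V_i=w_i\psi(\xi_i)/A$ and $s^2=\sum_i\mathbb E[V_i^2\mid\ell]$. Then $\mathbb Es^2=v^2$ and $\operatorname{Var}(s^2)\le C\sum_iw_i^4\le Ch$. In particular, $\mathbb P(s<v/2)\le Ch$.

On $\mathcal G\cap\{s\ge v/2\}$, apply (T4) conditionally on $\ell$ to
$$a^\top\tilde\beta/s=\sum_iV_i/s+R/s.$$
As the $i$th comparison variable, take the average of $R/s$ over $\xi_i$. The third moments sum to at most $C\sqrt h$. By Cauchy–Schwarz, each of the other two terms in (T4) is at most $\Gamma/s$.

On the same event, $\sup_z|\Phi(zv/s)-\Phi(z)|\le C|s^2-v^2|$. Therefore
$$\sup_z\big|\mathbb P(a^\top\tilde\beta/v\le z\mid\ell)-\Phi(z)\big|\le C\big(\sqrt h+\Gamma+|s^2-v^2|\big).$$
Take expectations and add the probabilities of $\mathcal E^c$ and $\{s<v/2\}$. The result is $C\gamma+Cpe^{-c/h}$, as claimed. ∎

### A.2 Leave-one-out sequence

The following lemma is deterministic and uses no symmetry. Put $\kappa=A/4$ and $L_1=L+1/\delta$.

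**Lemma 2.** *Let $\psi$ be as in Assumption 3, and let $h\le\kappa^2/(2L_1B)$. Suppose $H_0(u)\succeq(A/2)I$. Then $\tilde f(\cdot;u)$ is $\kappa$-strongly convex.*

*Let $u'\in\mathbb R^n$ be arbitrary, and let $u^{(i)}$ be $u$ with its $i$th entry replaced by $u_i'$. Then*
$$\sum_i\big(a^\top\tilde\beta(u)-a^\top\tilde\beta(u^{(i)})\big)^2\le(4B/\kappa)^2,\tag{5}$$
$$\sum_i\big(R(u)-R(u^{(i)})\big)^2\le C\Big(\|(H_0(u)-AI)a\|^2+\sum_jw_j^2t_j^2+h^2\Big).\tag{6}$$

*Proof.* **Curvature.** Let
$$D(s,t)=-\partial_t\phi(s,t)=\psi'(s-t)+\Omega''(t).$$
This function is $L_1$-Lipschitz in $t$. If $|t|\le2\delta$, then $D(s,t)\ge\psi'(s)-2L\delta$. If $|t|>2\delta$, then $D(s,t)\ge1\ge\psi'(s)$. Since $2L\delta=A/4$, the Hessian of $\tilde f(\cdot;u)$ is everywhere at least $H_0(u)-(A/4)I\succeq\kappa I$. Let $H$ denote this Hessian at $\tilde\beta(u)$.

**One perturbation.** Put $\Delta_i=\tilde\beta(u)-\tilde\beta(u^{(i)})$ and $K_{ji}=x_j^\top\Delta_i$. The stationarity equation for $u^{(i)}$ can be written as
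$$\sum_jx_j\,\phi(u_j,t_j-K_{ji})=g_ix_i,\tag{7}$$
where
$$g_i=\psi(u_i-t_i+K_{ii})-\psi(u_i'-t_i+K_{ii}).$$
The left side of (7) equals $-\nabla\tilde f(\tilde\beta(u^{(i)});u)$, and $|g_i|\le2B$. Strong convexity therefore gives
$$\|\Delta_i\|\le2B\sqrt h/\kappa.\tag{8}$$

**All perturbations together.** By Taylor's formula,
$$\phi(u_j,t_j-K_{ji})=\phi(u_j,t_j)+D(u_j,t_j)K_{ji}+N_{ji},\qquad|N_{ji}|\le\tfrac12L_1K_{ji}^2.$$
Let $\Delta$ be the $p\times n$ matrix with columns $\Delta_i$. Since $\sum_jx_j\phi(u_j,t_j)=0$, the $n$ equations (7) combine into
$$H\Delta=X^\top\operatorname{diag}(g)-X^\top N.\tag{9}$$
The absolute column and row sums of $N$ satisfy
$$\sum_j|N_{ji}|\le\tfrac12L_1\|\Delta_i\|^2,\qquad\sum_i|N_{ji}|\le\tfrac12L_1\|\Delta^\top x_j\|^2\le\tfrac12L_1h\|\Delta\|^2.$$
The Schur test (T5) and (8) now give
$$\|N\|\le\frac{L_1Bh}{\kappa}\|\Delta\|\le\frac\kappa2\|\Delta\|.$$
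Inserting this in (9) yields $\kappa\|\Delta\|\le2B+\frac\kappa2\|\Delta\|$. Hence $\|\Delta\|\le4B/\kappa$, which proves (5). It also follows that $\|N\|\le Ch$.

**The remainder.** Multiply (9) by $a^\top$ to obtain
$$A\big(R(u)-R(u^{(i)})\big)=w_i\big\{g_i-\psi(u_i)+\psi(u_i')\big\}-(N^\top w)_i-\big(\Delta^\top(H-AI)a\big)_i.$$
We bound the three terms in turn.

- By (8), the expression in braces has absolute value at most $2|t_i-K_{ii}|\le2|t_i|+Ch$.
- The vector $N^\top w$ has norm at most $Ch$.
- Since $D(u_j,0)=\psi'(u_j)$ and $\|X\|=1$, we have $\|(H-H_0(u))a\|^2\le L_1^2\sum_jw_j^2t_j^2$.

Squaring, summing over $i$, and using $\|\Delta\|\le C$ proves (6). ∎

### A.3 Proof of Proposition 1 under Assumption 1

Take $\ell_i=|\xi_i|$. Given $\ell$, we may write $\xi_i=\epsilon_i\ell_i$ with independent uniform signs. Since $\psi'$ is even, the event $\mathcal G=\{H_0\succeq(A/2)I\}$ is determined by $\ell$. By (T1), $\mathbb P(\mathcal G^c)\le pe^{-A/(8h)}$.

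Strong convexity follows from Lemma 2. Oddness follows from uniqueness and the identity $\tilde f(-\beta;-u)=\tilde f(\beta;u)$. This proves part 1.

Apply Lemma 2 with $u=\xi$ and $u'=-\xi$. On $\mathcal G$, inequality (5) holds for every sign vector, and $a^\top\tilde\beta$ has conditional mean zero. Hence (T2) gives part 2 with $\Lambda=4B/\kappa$.

Finally, $\operatorname{Var}_i(R)=\frac14(R(\xi)-R(\xi^{(i)}))^2$. Taking expectations in (6) and using (2) and (3) proves part 3. ∎

### A.4 Proof of Proposition 1 under Assumption 2

**Labels.** Put $q=k/(2b_0)$, which is at most $1/4$. Write the error law as $qU+(1-q)P'$, where $U$ is uniform on $[-k/2,k/2]$. The law $P'$ is symmetric, and its density on $[-k-\delta,k+\delta]$ lies between $1/(2b_0)$ and $2/b_1$.

Let the labels be i.i.d. Bernoulli$(q)$, and let $Z\sim N(0,I_n)$ be independent of them. Generate $\xi_i$ by applying to $\Phi(Z_i)$ the quantile function of $U$ if $\ell_i=1$, and that of $P'$ otherwise. Given $\ell$, the clipped vector $\bar\xi$ is then a $2b_0$-Lipschitz function of $Z$.

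Let $\kappa=q/2$ and $\mathcal G=\{\sum_i\ell_ix_ix_i^\top\succeq\kappa I\}$. By (T1), $\mathbb P(\mathcal G^c)\le pe^{-q/(8h)}$. For the rest of the proof, fix $\ell$ in $\mathcal G$.

**Curvature and concentration.** If $\ell_i=1$, then $|\bar\xi_i|\le k/2$, and $t\mapsto\phi(\bar\xi_i,t)$ decreases at rate at least one. Indeed, the Huber term has slope $-1$ for $|t|\le2\delta\le k/2$, and the penalty has slope $-1$ beyond. The other terms are nonincreasing. So $\tilde f$ is $\kappa$-strongly convex, and oddness follows as before.

Let $u,u'$ be two possible values of $\bar\xi$, and put $t_j'=x_j^\top\tilde\beta(u')$. Strong convexity gives
$$\kappa\|\tilde\beta(u)-\tilde\beta(u')\|\le\Big\|\sum_jx_j\{\psi(u_j-t_j')-\psi(u_j'-t_j')\}\Big\|\le\|u-u'\|.\tag{10}$$
Thus $\tilde\beta$ is a Lipschitz function of $Z$ with constant $\Lambda=2b_0/\kappa$. Part 2, and hence (3), follows from (T2).

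**Observations near a kink.** Define
$$\zeta_j=\min\big\{\delta,\ \big||\bar\xi_j|-k\big|\big\},\qquad S=\{j:|t_j|\ge\zeta_j\}.$$
The upper bound on the density gives $\mathbb P(\zeta_j\le s\mid\ell)\le Cs$ for all $s>0$.

Let $t_j^\circ$ be the value of $t_j$ after $Z_j$ is replaced by an independent copy. The first inequality in (10) gives $|t_j-t_j^\circ|\le2kh/\kappa$. Given $\ell$, the variable $t_j^\circ$ is independent of $\zeta_j$ and has the same law as $t_j$. By (3),
$$\mathbb P(j\in S\mid\ell)\le C\big(\mathbb E[|t_j^\circ|\mid\ell]+h\big)\le C\sqrt h.\tag{11}$$

**The remainder.** Stationarity gives
$$AR(u)=\sum_jw_j\{\phi(u_j,t_j)-\psi(u_j)+At_j\}.$$
Consequently,
$$A\big(R(u')-R(u)\big)=a^\top(AI-H_0(u))\big(\tilde\beta(u')-\tilde\beta(u)\big)+\sum_jw_je_j,$$
where
$$e_j=\{\phi(u_j',t_j')-\psi(u_j')\}-\{\phi(u_j,t_j)-\psi(u_j)\}+\psi'(u_j)(t_j'-t_j).$$

We always have $|e_j|\le|u_j'-u_j|+2|t_j'-t_j|$. If $j\notin S$, then $|t_j|<\delta$, and $u_j$ and $u_j-t_j$ lie in the interior of the same linear piece of $\psi$. In that case $e_j=0$ for all $u'$ sufficiently near $u$.

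By (10) and Cauchy–Schwarz, at every point where the Lipschitz function $Z\mapsto R$ is differentiable,
$$\|\nabla_ZR\|^2\le C\Big(\|(H_0-AI)a\|^2+\sum_{j\in S}w_j^2\Big).$$
The one-dimensional Poincaré inequality (T3) gives $\sum_i\mathbb E[\operatorname{Var}_i(R)\mid\ell]\le\mathbb E[\|\nabla_ZR\|^2\mid\ell]$. Now average over $\ell$ in $\mathcal G$ and use (2) and (11). The result is $C(h+\sqrt h)$, which proves part 3. ∎

### A.5 Proof of Corollary 1

On $\mathcal E$, we have $\hat r_j=\xi_j-t_j$ and $|\psi(\hat r_j)^2-\psi(\xi_j)^2|\le C|t_j|$. The difference $|\psi'(\hat r_j)-\psi'(\xi_j)|$ is at most $L|t_j|$ under Assumption 1, and at most $\mathbf 1\{j\in S\}$ under Assumption 2. By (3) and (11), all these bounds have expectation at most $C\sqrt h$ on $\mathcal E$.

Since $n\ge1/h\to\infty$, the law of large numbers gives $\hat v\to v$ in probability. Slutsky's lemma finishes the proof. ∎

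## B Proof of Lower Bound Theorem 3

In both parts, take $\beta^*=0$ and $a=\mathbf 1$, the all-ones vector. The one-way layout repeats each standard basis vector $m$ times as a row. We denote the errors in cell $g$ by $\xi_{g1},\dots,\xi_{gm}$.

**Part 1.** Add to this layout one row $\eta\mathbf 1^\top$, with error $\xi_0$ and $0<\eta\le p^{-1/2}$. Then $X^\top X=mI+\eta^2\mathbf 1\mathbf 1^\top$. It follows that $h\le1/m$ and $\|a\|_X^2\le p/m$.

Let $F_g(t)=\sum_j\rho(\xi_{gj}-t)$. Its derivative is continuous and nondecreasing. It vanishes exactly on an interval $[l_g,r_g]$ contained in $[\min_j\xi_{gj},\max_j\xi_{gj}]$. Every minimizer of $f$ satisfies
$$F_g'(\hat\beta_g)=\eta\,\psi\big(\xi_0-\eta\mathbf 1^\top\hat\beta\big),\qquad g=1,\dots,p.\tag{12}$$

Fix $p$ and the errors, with $\xi_0\ne0$, and let $\eta\to0$. The right side of (12) tends to zero, so $\hat\beta_g$ approaches $[l_g,r_g]$, uniformly over minimizers. Hence the right side eventually has the sign of $\xi_0$. This forces $\hat\beta_g\to r_g$ for all $g$ if $\xi_0>0$, and $\hat\beta_g\to l_g$ for all $g$ if $\xi_0<0$.

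We can therefore choose a deterministic $\eta=\eta_p$ such that, with probability at least $1-1/p$, every minimizer satisfies
$$\Big|\mathbf 1^\top\hat\beta-\mathbf 1\{\xi_0>0\}\sum_gr_g-\mathbf 1\{\xi_0<0\}\sum_gl_g\Big|\le1.$$

By symmetry, $l_g$ has the law of $-r_g$. Thus $\mu:=\mathbb Er_g=\frac12\mathbb E(r_g-l_g)$. Let $\theta=\mathbb P(\xi>k+1)$. With probability $\theta^m$, the first $m/2$ errors of a cell exceed $k+1$ and the others lie below $-k-1$. On that event $F_g'$ vanishes on $[-1,1]$. Hence $\mu\ge\theta^m$.

Take $c_1=1/(4\log(1/\theta))$, so that $p\mu\ge p^{3/4}$. Since $\mathbb Er_g^2\le m$, Chebyshev's inequality gives
$$\sum_gr_g=p\mu+O_p(\sqrt{pm}),\qquad\sum_gl_g=-p\mu+O_p(\sqrt{pm}).$$
Therefore $\mathbf 1^\top\hat\beta/(p\mu)-\operatorname{sign}(\xi_0)\to0$ in probability. The claim follows with $s_p=p\mu/(v\|a\|_X)\ge p^{1/4}/v$.

**Part 2.** Since $m=o(\log p)$, we have $p^{-1/(2m)}\to0$. So there is a symmetric law with $\mathbb P(\xi\ge p)\ge p^{-1/(2m)}$ for all large $p$.

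The cell estimates $\hat\beta_g$ are unique, independent and symmetric, and $\hat\beta_g\ge\min_j\xi_{gj}$. Thus $\mathbb P(\hat\beta_g\ge p)\ge p^{-1/2}$. Lévy's inequality (T5) gives
$$\mathbb P(|\mathbf 1^\top\hat\beta|\ge p)\ge\tfrac12\big\{1-(1-p^{-1/2})^p\big\}\to\tfrac12.$$
Since $\|a\|_X\le\sqrt p$, the sequence $T_a$ is not tight. ∎

## C Proofs under Asymmetric Errors

### C.1 Proof of Theorem 4

We use the normalization and notation of Appendix A. The hypothesis implies $h\to0$ and, eventually, $p\le h^{-2}$. Let $\lambda$ be the smallest eigenvalue of $H_0$, and let $\mathcal G=\{\lambda\ge A/2\}$. By (T1), $\mathbb P(\lambda<7A/8)\le pe^{-c/h}$.

**Euclidean error.** Put $\bar\beta=A^{-1}\sum_ix_i\psi(\xi_i)$ and $\bar t_j=x_j^\top\bar\beta$. The summands are independent, bounded and centered. Hence $\mathbb E\bar t_j^{\,2r}\le Ch_j^r$ for $r=1,2,3$, and $\mathbb E\|\bar\beta\|^4\le Cp^2$.

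On $\mathcal G$, strong convexity and Taylor's formula give
$$\kappa\|\tilde\beta-\bar\beta\|\le\|\nabla\tilde f(\bar\beta;\xi)\|\le\|(H_0-AI)\bar\beta\|+\tfrac12L_1\Big(\sum_j\bar t_j^{\,4}\Big)^{1/2}.$$
With $d_i=\psi'(\xi_i)-A$, we have
$$A(H_0-AI)\bar\beta=\sum_{i,j}d_i\,\psi(\xi_j)\,(x_i^\top x_j)\,x_i.$$
The diagonal part has squared norm at most $B^2\sum_ih_i^2$. Off the diagonal, terms belonging to different unordered pairs are orthogonal in $L^2$. Their total second moment is at most $2B^2\sum_ih_i\sum_j(x_i^\top x_j)^2=2B^2\sum_ih_i^2$. Since $\sum_ih_i^2\le hp$, we obtain
$$\mathbb E\big[\mathbf 1_{\mathcal G}\|\tilde\beta-\bar\beta\|^2\big]\le Chp,\qquad\mathbb E[\mathbf 1_{\mathcal G}\,t_j^2]\le C(h+h^2p).\tag{13}$$

**The truncation is inactive.** We have $\max_j|t_j|\le\max_j|\bar t_j|+\sqrt h\,\|\tilde\beta-\bar\beta\|$. The first term tends to zero in probability because $\sum_j\mathbb E\bar t_j^{\,6}\le Ch^2p$. The second does so by (13). As in Appendix A.1, $\hat\beta=\tilde\beta$ with probability tending to one.

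**Fluctuations.** Let $\chi=\min\{1,(4\lambda/A-2)_+\}$. This cutoff vanishes off $\mathcal G$ and equals one when $\lambda\ge3A/4$. Set $b=\mathbb E[\chi(\tilde\beta-\bar\beta)]$. Then $\mathbb E[\chi R]=a^\top b$, and $\|b\|\le C\sqrt{hp}$ by (13).

Let a superscript $(i)$ indicate that $\xi_i$ has been replaced by an independent copy. By (T3) and exchangeability,
$$\operatorname{Var}(\chi R)\le\sum_i\mathbb E\big[(\chi R-\chi^{(i)}R^{(i)})^2\,\mathbf 1\{\chi\ge\chi^{(i)}\}\big].$$
Write
$$\chi R-\chi^{(i)}R^{(i)}=(\chi-\chi^{(i)})R+\chi^{(i)}(R-R^{(i)}).$$
When $\chi\ge\chi^{(i)}$, both terms vanish off $\mathcal G$.

Replacing one error changes $\lambda$ by at most $h_i$, so $|\chi-\chi^{(i)}|\le4h_i/A$. For small $h$, the inequality $\chi>\chi^{(i)}$ also forces $\lambda<7A/8$. On $\mathcal G$, strong convexity gives $\|\tilde\beta\|\le A\|\bar\beta\|/\kappa$, and hence $|R|\le C\|\bar\beta\|$. By Cauchy–Schwarz, the first terms contribute at most
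$$C\,hp\cdot p\cdot(pe^{-c/h})^{1/2}\to0.$$
By (6), (2) and (13), the second terms contribute at most $C(h+h^2p)\to0$.

Thus $\operatorname{Var}(\chi R)\to0$. Since $\mathbb P(\chi=1)\to1$, we conclude that $a^\top(\hat\beta-b)=a^\top\bar\beta+o_p(1)$. Lindeberg's theorem gives $a^\top\bar\beta/v\Rightarrow N(0,1)$. ∎

### C.2 Proof of Theorem 5

Take a smooth odd $\psi$ with $0\le\psi'\le1$, $\psi(t)=t$ on $[-1,1]$, and $\psi=3/2$ on $[2,\infty)$. Let $\xi$ equal $1/2$ with probability $3/4$ and $-3$ otherwise. Then $\mathbb E\psi(\xi)=0$, $A=\sigma^2=3/4$ and $v^2=4/3$.

Use the one-way layout with $p$ cells of size $m$, and add $m$ rows equal to $\eta\mathbf 1^\top$. We take $\eta=0$ in part 1 and $\eta=p^{-1/2}$ in part 2. In both cases $p/n\le h\le1/m$, so $h\sim1/m$. With $\beta^*=0$ and $a=\mathbf 1$, we have
$$\|a\|_X^2=\frac{p}{m(1+\eta^2p)}.$$

Let $\pi_g$ be the fraction of errors in cell $g$ that equal $1/2$. Since $\log p=o(m)$, Hoeffding's inequality gives $\max_g|\pi_g-3/4|\le1/10$ with probability tending to one. On that event, define
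$$\beta_g=2-\frac{3(1-\eta)}{2\pi_g}.$$
For large $p$ we have $|\beta_g|<1/2$. Therefore
$$\frac1m\sum_j\psi(\xi_{gj}-\beta_g)=\pi_g\big(\tfrac12-\beta_g\big)-\tfrac32(1-\pi_g)=-\tfrac32\eta.$$
So $\beta$ is a stationary point of $f$ if $\eta=0$, or if all added rows have residual greater than $2$. It is then the unique minimizer, because the Hessian near $\beta$ is at least $m\min_g\pi_g\,I$.

On the same event,
$$\beta_g=2\eta+(1-\eta)\big\{\tfrac83(\pi_g-\tfrac34)-Q_g\big\},\qquad Q_g=\frac{8(\pi_g-3/4)^2}{3\max\{\pi_g,1/2\}}.$$
The $Q_g$ are i.i.d., with $1/(2m)\le\mathbb EQ_g\le1/m$ and $\mathbb EQ_g^2\le C/m^2$. The linear term has variance $v^2/m$. The central limit theorem and Chebyshev's inequality give
$$\mathbf 1^\top\beta=2\eta p-(1-\eta)p\,\mathbb EQ_1+v\sqrt{p/m}\;Z_p,\qquad Z_p\Rightarrow N(0,1).\tag{14}$$

In part 1, equation (14) shows that $T_a$ equals $Z_p$ minus a deterministic shift of at least $\sqrt{p/m}/(2v)$, with probability tending to one. This proves the first claim.

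In part 2, equation (14) gives
$$\eta\mathbf 1^\top\beta\le2-(1-\eta)\frac{\sqrt p}{2m}+o_p(1)\to-\infty.$$
All added rows therefore have residual greater than $2$, and $\hat\beta=\beta$, with probability tending to one. Since $\|a\|_X^2=p/(2m)$, equation (14) yields $T_a-\mu_p\Rightarrow N(0,2)$ for suitable constants $\mu_p$. ∎

## D Technical Lemmas

**(T1) Matrix Chernoff bound** (Tropp, 2012, Theorem 1.1). Let $M_i$ be independent positive semidefinite $p\times p$ matrices with $\|M_i\|\le h$ and $\sum_i\mathbb EM_i=\mu I$. For $\epsilon\in[0,1]$,
$$\mathbb P\Big(\lambda_{\min}\Big(\sum_iM_i\Big)\le(1-\epsilon)\mu\Big)\le pe^{-\epsilon^2\mu/(2h)}.$$

**(T2) Concentration** (Boucheron et al., 2013, Theorems 5.6 and 6.7). The bound $\mathbb P(|F-\mathbb EF|>t)\le2e^{-t^2/(2\Lambda^2)}$ holds in each of the following cases.

- $F$ is a $\Lambda$-Lipschitz function of a standard Gaussian vector.
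- $F$ is a function of independent uniform signs, and $\sum_i(F-F^{(i)})^2\le\Lambda^2$ everywhere. Here $F^{(i)}$ is the value after flipping the $i$th sign.

**(T3) Variance inequalities** (Boucheron et al., 2013, Theorems 3.1 and 3.20). Let $F$ be a square-integrable function of independent variables, and let $F^{(i)}$ be its value after resampling the $i$th variable. Then
$$\operatorname{Var}F\le\sum_i\mathbb E\operatorname{Var}_i(F)=\tfrac12\sum_i\mathbb E(F-F^{(i)})^2.$$
If $G$ is Lipschitz and $Z\sim N(0,1)$, then $\operatorname{Var}G(Z)\le\mathbb EG'(Z)^2$.

**(T4) Nonlinear Berry–Esseen bound** (Chen and Shao, 2007, Theorem 2.1). Let $\xi_1,\dots,\xi_n$ be independent. Let $V_i$ be a centered function of $\xi_i$, with $\sum_i\mathbb EV_i^2=1$, and put $V=\sum_iV_i$. Let $R$ be a function of all the variables, and let $R_i$ be a function of $(\xi_j)_{j\ne i}$. Then
$$\sup_z|\mathbb P(V+R\le z)-\Phi(z)|\le6.1\sum_i\mathbb E|V_i|^3+\mathbb E|VR|+\sum_i\mathbb E|V_i(R-R_i)|.$$

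**(T5) Schur's test and Lévy's inequality.** Every matrix $N$ satisfies
$$\|N\|^2\le\Big(\max_i\sum_j|N_{ji}|\Big)\Big(\max_j\sum_i|N_{ji}|\Big).$$
Independent symmetric random variables $Y_g$ satisfy $\mathbb P(\max_g|Y_g|\ge t)\le2\,\mathbb P(|\sum_gY_g|\ge t)$ for every $t>0$.
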